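\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\dn}{\,d\mathfrak n}
\newcommand{\D}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} \textit{#2.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Uniqueness for nonlocal parabolic and local elliptic\\ $p$-Laplace equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Cauchy problem for
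\[
\partial_tu+\mathrm{P.V.}\int_{\RR^N}K(x,y,t)|u(x,t)-u(y,t)|^{p-2}(u(x,t)-u(y,t))\,dy=0
\]
has exactly one solution of finite mass for every finite signed measure as initial datum. Here $K$ is measurable and comparable to $|x-y|^{-N-sp}$, and $p>2N/(N+s)$. A variant of the argument shows that $-\dv A(x,\nabla u)=\mu$ has exactly one renormalized solution for every finite signed measure $\mu$, when $A$ is a homogeneous field of $p$-Laplace type with measurable coefficients. For these operators, which include the $p$-Laplacian, this answers the uniqueness question left open by Dal Maso, Murat, Orsina and Prignet.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns uniqueness for equations of $p$-Laplace type whose data are measures. The two model problems are
\begin{equation}\label{model1}
\partial_tu+\mathrm{P.V.}\int_{\RR^N}\frac{|u(x,t)-u(y,t)|^{p-2}(u(x,t)-u(y,t))}{|x-y|^{N+sp}}\,dy=0,\qquad u(\cdot,0)=\mu,
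\end{equation}
and
\begin{equation}\label{model2}
-\dv(|\nabla u|^{p-2}\nabla u)=\mu\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om .
\end{equation}
We allow measurable coefficients and an arbitrary finite signed measure $\mu$, and show that each problem has exactly one solution (Theorems \ref{thmA} and \ref{thmB}). The difficulty is the same in both. The usual $L^1$ comparison of two solutions leaves a defect measure where the datum is singular, and this measure must be shown to vanish. We use three tools.
\begin{itemize}
\item The ``good term'' of nonlocal energy estimates, which couples the positive and negative parts of a function. It replaces De Giorgi's isoperimetric inequality in the work of Caffarelli, Chan and Vasseur \cite{CCV}, Cozzi \cite{Co}, and Adimurthi, Prasad and Tewary \cite{APT}. We apply it to the difference of two solutions, where it appears as the dissipation in Kato's inequality.
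\item DiBenedetto's intrinsic scaling \cite{DB}. We perform it at a typical point of a measure and along doubling scales, as in the theory of tangent measures \cite{Preiss}.
\item For \eqref{model2}, which has no good term, an energy estimate for the quotient of two solutions. It is related to the Picone and D\'\i az--Sa\'a inequalities \cite{DS}, but its test functions are bounded, so only the total variation of the data enters. We combine it with the potential estimate of Kilpel\"ainen and Mal\'y \cite{KM}.
\end{itemize}

The proof for \eqref{model1} rests on a nonlocal effect: the positive and negative parts of $u-v$ annihilate each other at a distance. It does not extend to the local evolution equation (see Remark \ref{rem:open}).

\subsection{A brief history of the evolution problem}

H\"older continuity for \eqref{model1} with measurable kernels was proved in \cite{APT,Liao}. More recent work gives a Harnack inequality for $p>2$ \cite{Pr} and gradient estimates for the model kernel \cite{GJS}. These results describe a solution at positive times. They do not say whether its initial trace determines it.

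Integrable data are treated in \cite{MRT,AABP}. For the model kernel and $p>2N/(N+s)$, V\'azquez \cite{V1,V2} constructed the self-similar solution issuing from a Dirac mass. Uniqueness for general measures is known for the fractional heat equation \cite{BSV} and for porous medium equations \cite{Pi,GMP}. Those proofs use duality or potentials of a linear operator, which are not available for \eqref{model1}. For the local $p$-Laplace evolution, DiBenedetto and Herrero \cite{DH} proved uniqueness for data attained in $L^1_{\rm loc}$, and Kamin and V\'azquez \cite{KV} treated the Dirac mass. We know of no earlier uniqueness theorem for \eqref{model1} with $p\ne2$ and general measures.

\subsection{On the history of the stationary problem}

Boccardo and Gallou\"et \cite{BG} constructed solutions of \eqref{model2} by approximation. With measurable coefficients, distributional solutions need not be unique even for linear equations \cite{Se}, so a notion of solution has to be chosen. Uniqueness is known for linear equations \cite{St}, for $\mu\in L^1$ \cite{B6}, for measures that do not charge sets of zero $p$-capacity \cite{BGO}, for $p=N$ \cite{GIS,DHM}, and for the $p$-Laplacian with a Dirac mass \cite{KiV}.

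Dal Maso, Murat, Orsina and Prignet \cite{DMOP} introduced renormalized solutions for general measures and proved existence and stability. They obtained uniqueness only under extra hypotheses on the two solutions, such as boundedness of their difference. For $\mu\ge0$, renormalized solutions are locally the same as superharmonic functions \cite{KKT}. To our knowledge, unconditional uniqueness for $2\neq p<N$ has remained open even for the $p$-Laplacian and $\mu\ge0$.

\section{Notations and Auxiliary Results}

\subsection{Notations}
\begin{description}
\item[N1:] $B_r(x)$ is an open ball and $B_r=B_r(0)$. A \emph{cutoff for $B_r(x)$} is a function $\eta\in C_c^\infty(B_{2r}(x))$ with $0\le\eta\le1$, $\eta=1$ on $B_r(x)$ and $|\nabla\eta|\le2/r$.
\item[N2:] $J(a)=|a|^{p-2}a$, $T_ka=\max\{-k,\min\{a,k\}\}$, $a_\pm=\max\{\pm a,0\}$ and $p'=p/(p-1)$.
\item[N3:] For $f$ on $\RR^N$ we set $\delta f=f(x)-f(y)$ and $\overline f=\frac12(f(x)+f(y))$, so that $\delta(fg)=\delta f\,\overline g+\overline f\,\delta g$. We write $d\mathfrak n=|x-y|^{-N-sp}dx\,dy$.
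\item[N4:] Constants $C,c>0$ depend only on the data $N,p,s,\Lambda$, unless a further dependence is indicated.
\end{description}

\subsection{Structure of the equations}
Let $s\in(0,1)$, $p>1$ and $\Lambda\ge1$. The kernel $K$ is measurable, symmetric in $(x,y)$, and satisfies
\[
\Lambda^{-1}|x-y|^{-N-sp}\le K(x,y,t)\le\Lambda|x-y|^{-N-sp}.
\]
The evolution equation is
\begin{equation}\label{par}
\partial_tu+\mathrm{P.V.}\int_{\RR^N}K(x,y,t)J(u(x,t)-u(y,t))\,dy=0\quad\text{in }\RR^N\times(0,T].
\end{equation}
For this equation we always assume
\begin{equation}\label{range}
\lambda:=sp+N(p-2)>0,\qquad\text{that is,}\qquad p>\frac{2N}{N+s}.
\end{equation}

The stationary problem is posed in a bounded open set $\Om\subset\RR^N$:
\begin{equation}\label{ell}
-\dv A(x,\nabla u)=\mu\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om.
\end{equation}
The field $A$ is measurable in $x$, a variable that we usually omit. For $b\in\RR$ and $\xi\ne\zeta$ it satisfies
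\begin{equation}\label{A}
\begin{gathered}
A(b\xi)=J(b)A(\xi),\qquad |A(\xi)-A(\zeta)|\le\Lambda(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|,\\
(A(\xi)-A(\zeta))\cdot(\xi-\zeta)\ge\Lambda^{-1}(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2 .
\end{gathered}
\end{equation}
An example is $A=a(x)|\xi|^{p-2}\xi$, with $a$ measurable and bounded between positive constants. For \eqref{ell} we assume $1<p\le N$. If $p>N$, every measure belongs to $W^{-1,p'}(\Om)$ and uniqueness is classical.

\subsection{Function spaces}
We write $[f]^p=\iint_{\RR^N\times\RR^N}|\delta f|^p\dn$. Sobolev functions are identified with their quasicontinuous representatives. A measure is \emph{diffuse} if it vanishes on sets of zero $p$-capacity. Every finite signed measure on $\Om$ splits as $\mu=\mu_0+\mu_s$, where $\mu_0$ is diffuse and $\mu_s=\mu_s^+-\mu_s^-$ is concentrated on a set of zero $p$-capacity. \emph{Narrow} convergence is tested against bounded continuous functions, and \emph{vague} convergence against compactly supported ones.

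\subsection{Definition of solutions}
\begin{definition}
A \emph{solution of finite mass} of \eqref{par} is a function $u\in C((0,T];L^2_{\rm loc}(\RR^N))$ such that $\sup_t\|u(t)\|_{L^1(\RR^N)}<\infty$, $\int_\tau^T[u(t)]^p\,dt<\infty$ for every $\tau>0$, and
\[
\int u\varphi\,dx\,\Big|_\tau^t+\frac12\int_\tau^t\!\!\iint KJ(\delta u)\,\delta\varphi\,dx\,dy\,dt=0
\]
for all $\varphi\in C_c^\infty(\RR^N)$ and $0<\tau<t\le T$. Its \emph{initial trace} is the vague limit of $u(t)\,dx$ as $t\downarrow0$.
\end{definition}

The next definition is one of the equivalent forms given in \cite[Section 2]{DMOP}.

\begin{definition}\label{def:ren}
A measurable, a.e.\ finite function $u$ is a \emph{renormalized solution} of \eqref{ell} if the following hold.
\begin{enumerate}
\item $T_ku\in W_0^{1,p}(\Om)$ for all $k>0$, and $|\nabla u|^{p-1}\in L^b(\Om)$ for all $b<N/(N-1)$. Here $\nabla u:=\nabla T_ku$ on $\{|u|<k\}$.
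\item There are nonnegative finite diffuse measures $\lambda_k^\pm$, concentrated on $\{u=\pm k\}$, with $\lambda_k^\pm\to\mu_s^\pm$ narrowly as $k\to\infty$, such that
\begin{equation}\label{ren}
\int_\Om A(\nabla T_ku)\cdot\nabla\varphi\,dx=\int_\Om\varphi\,d\mu_k^u,\qquad \mu_k^u:=\mathbf 1_{\{|u|<k\}}\mu_0+\lambda_k^+-\lambda_k^-,
\end{equation}
for all $\varphi\in W_0^{1,p}(\Om)\cap L^\infty(\Om)$.
\end{enumerate}
\end{definition}

Such a function is finite quasi-everywhere and solves \eqref{ell} in distributions. Taking $\varphi=T_ku$ gives $\int|\nabla T_ku|^p=O(k)$. Summing over dyadic levels, we obtain
\begin{equation}\label{log}
\frac{|\nabla u|}{1+|u|}\in L^p(\Om).
\end{equation}

\subsection{Auxiliary results}
We use Besicovitch's differentiation theorem. If $\nu,m$ are nonnegative Radon measures, then for $m$-a.e.\ $x$ the ratio $\nu(B_r(x))/m(B_r(x))$ converges as $r\to0$. The limit is finite and equals the density of the absolutely continuous part of $\nu$ with respect to $m$.

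The other results in this subsection are needed only for \eqref{ell}.

\begin{theorem}[{\cite[Sections 2 and 3]{DMOP}, \cite{KKT}}]\label{dmop}
Renormalized solutions exist for every finite signed measure. A renormalized solution with datum $\sigma\ge0$ is nonnegative and has an $A$-superharmonic representative with Riesz measure $\sigma$.

Let $\sigma=\sigma_0+\sigma_s\ge0$, and let $\rho_k\ge0$ converge narrowly to $\sigma_s$. Then any sequence of renormalized solutions with data $\sigma_0+\rho_k$ has a subsequence converging a.e.\ to a renormalized solution with datum $\sigma$.
\end{theorem}

\begin{theorem}\label{super}
Let $z\ge0$ be $A$-superharmonic in an open set $O$, with Riesz measure $\sigma$.
\begin{enumerate}
\item[\rm(a)] {\rm\cite[Chapters 3 and 7]{HKM}} If $B_{2r}(x)\subset O$ and $0<b<N(p-1)/(N-1)$, then
\[
\Big(\fint_{B_r(x)}z^b\Big)^{1/b}+r\Big(\fint_{B_r(x)}|\nabla z|^b\Big)^{1/b}\le C_b\inf_{B_r(x)}z .
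\]
If $z>0$, then also $\fint_{B_r(x)}|\nabla\log z|^p\le Cr^{-p}$.
\item[\rm(b)] {\rm\cite[Chapter 7]{HKM}} For a ball $B\Subset O$, the Poisson modification $P$ of $z$ in $B$ is $A$-superharmonic in $O$ and $A$-harmonic in $B$. It equals $z$ outside $B$, and $\inf_{\partial B}z\le P\le z$ in $B$.
\item[\rm(c)] {\rm\cite[Theorem 1.6]{KM}} If $B_{3R}(x)\subset O$, then
\[
z(x)\le C\inf_{B_R(x)}z+C\,\mathbf W^\sigma(x,2R),\qquad \mathbf W^\sigma(x,R):=\int_0^R\Big(\frac{\sigma(B_\rho(x))}{\rho^{N-p}}\Big)^{\frac1{p-1}}\frac{d\rho}\rho .
\]
\end{enumerate}
\end{theorem}

\begin{lemma}\label{wolff}
If $\sigma\ge0$ is finite, then $\mathbf W^\sigma(x,1)=\infty$ for $\sigma_s$-a.e.\ $x$.
\end{lemma}
\begin{proof}
The restriction $\sigma'$ of $\sigma$ to $\{\mathbf W^\sigma(\cdot,1)\le k\}$ satisfies $\int\mathbf W^{\sigma'}(\cdot,1)\,d\sigma'<\infty$.By Wolff's inequality \cite{HW}, $\sigma'\in W^{-1,p'}$, so $\sigma'$ is diffuse.
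\end{proof}

\begin{lemma}\label{alg}
Let $\mathcal M=(A(\xi)-A(\zeta))\cdot(\xi-\zeta)$ and $0<\alpha<1/2$. Then
\[
|\xi-\zeta|\le\alpha|\zeta|+C_\alpha\mathcal M^{1/p},\qquad |A(\xi)-A(\zeta)|\le C\alpha|\zeta|^{p-1}+C_\alpha\mathcal M^{1/p'} .
\]
\end{lemma}
\begin{proof}
If $|\xi-\zeta|\le\alpha|\zeta|$, then $|\xi|+|\zeta|$ is comparable to $|\zeta|$. Otherwise $|\xi-\zeta|\le|\xi|+|\zeta|\le(1+2/\alpha)|\xi-\zeta|$. In both cases apply \eqref{A}.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thmA}
Assume \eqref{range}. Every solution of finite mass of \eqref{par} has an initial trace, which is a finite signed measure. Every finite signed measure on $\RR^N$ is the initial trace of exactly one such solution. If $u,v$ have initial traces $\mu_1,\mu_2$, then
\begin{equation}\label{contr}
\int_{\RR^N}(u-v)_+(x,t)\,dx\le(\mu_1-\mu_2)^+(\RR^N)\qquad\text{for all }t\in(0,T].
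\end{equation}
\end{theorem}

\begin{theorem}\label{thmB}
Assume \eqref{A}. For every bounded open set $\Om$ and every finite signed measure $\mu$ on $\Om$, problem \eqref{ell} has exactly one renormalized solution.
\end{theorem}

In particular, fundamental solutions of \eqref{par} and renormalized Green functions of \eqref{ell} are unique, with no regularity of the coefficients.

\section{Preliminary Results}\label{sec3}

In Sections \ref{sec3} and \ref{sec4}, ``solution'' means solution of finite mass of \eqref{par}. For a time interval $I$ and $\rho>0$, define
\begin{align*}
\Phi_\rho(u;I)&=\int_I\iint_{B_\rho\times\RR^N}|\delta u|^{p-1}\min\Big\{1,\frac{|x-y|}\rho\Big\}\dn\,dt,\\
G_\rho(u;I)&=\rho^{-sp}\int_I\int_{B_{2\rho}}|u|^{p-1}dx\,dt+\rho^{-1}\int_I\iint_{B_{2\rho}\times B_{2\rho}}|\delta u|^{p-1}|x-y|\dn\,dt .
\end{align*}
If $\eta$ is a cutoff for $B_\rho$, then $\int_I\iint K|\delta u|^{p-1}|\delta\eta|\le C\Phi_{2\rho}(u;I)$. H\"older's inequality gives
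\begin{equation}\label{crude}
\Phi_\rho(u;I)\le C\rho^{(N-sp)/p}\int_I[u]^{p-1}dt .
\end{equation}

For $r,h>0$ the function
\begin{equation}\label{scale}
\tilde u(x,t)=h^{-1}u(x_0+rx,\ r^{sp}h^{2-p}t)
\end{equation}
solves an equation of the form \eqref{par} with the same $\Lambda$. This change of variables divides masses, $\Phi$ and $G$, taken over corresponding sets, by $hr^N$.

\subsection{Energy estimates}
Let $u,v$ be solutions, possibly with $v=0$, and put
\[
w=u-v,\qquad Y=J(\delta u)-J(\delta v).
\]
Note that $Y$ has the sign of $\delta w$. Let $\Theta\in C^1(\RR)$ be bounded, Lipschitz and nondecreasing, and let $\Psi(a)=\int_0^a\Theta$. For $\eta\in C_c^\infty(\RR^N)$ we test the difference of the equations with $\Theta(w)\eta$, using Steklov averages as usual. This gives
\begin{equation}\label{chain}
\int\Psi(w)\eta\,\Big|_\tau^t+\frac12\int_\tau^t\!\!\iint KY\,\delta\Theta(w)\,\overline\eta=-\frac12\int_\tau^t\!\!\iint KY\,\overline{\Theta(w)}\,\delta\eta .
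\end{equation}
The second integrand is nonnegative when $\eta\ge0$. Taking $v=0$ and $\Theta\to\sgn$, we obtain
\begin{equation}\label{mass}
\int_{B_\rho}|u(t)|\le\int_{B_{2\rho}}|u(\tau)|+C\Phi_{2\rho}(u;(\tau,t)).
\end{equation}

The next lemma is a nonlocal form of the estimates in \cite{BG}.

\begin{lemma}\label{unit}
There are $q>1$ and $\kappa\in(0,1)$, depending only on the data, with the following property. Let $I=(\tau,t)$ with $\tau>0$ and $|I|\le1$. If $\sup_{[\tau,t]}\int_{B_4}|u|\le1$ and $\Phi_4(u;I)\le1$, then
\[
\int_I\int_{B_2}|u|^q\le C,\qquad G_1(u;I)\le C|I|^\kappa .
\]
\end{lemma}
\begin{proof}
By \eqref{range} we can fix $\vartheta\in(0,1)$ with $\vartheta\le sp/N$ and $p-1+\vartheta>1$. Then fix $\ve\in(0,p-1)$ so small that
\[
q:=p-1-\ve+\vartheta>\max\{1,\ (1+\ve)(p-1)\}.
\]
Use \eqref{chain} with $v=0$, a cutoff for $B_2$, and $\Theta(a)=\sgn(a)(1-(1+|a|)^{-\ve})$. With $\omega=1+\max\{|u(x,t)|,|u(y,t)|\}$, this gives
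\begin{equation}\label{bg}
\int_I\iint_{B_2\times B_2}|\delta u|^p\omega^{-1-\ve}\dn\,dt\le C .
\end{equation}
The function $g=(1+|u|)^{(p-1-\ve)/p}$ satisfies $|\delta g|^p\le|\delta u|^p\omega^{-1-\ve}$ and $\|g(t)\|_{L^1(B_2)}\le C$. By \eqref{bg} and the fractional Sobolev--Poincar\'e inequality,
\[
\int_I\|g\|^p_{L^{p/(1-\vartheta)}(B_2)}\,dt\le C .
\]
Since $(1+|u|)^q=g^p(1+|u|)^\vartheta$, H\"older's inequality and the bound on the mass yield the first claim.

Consequently
\[
\int_I\int_{B_2}(1+|u|)^{(1+\ve)(p-1)}\le C|I|^{p\kappa},\qquad p\kappa:=1-\frac{(1+\ve)(p-1)}q .
\]
This bounds the first term of $G_1$. By H\"older's inequality and \eqref{bg}, the second term is at most
\[
C\Big(\int_I\iint_{B_2\times B_2}\omega^{(1+\ve)(p-1)}|x-y|^p\dn\,dt\Big)^{1/p}\le C|I|^\kappa.\qedhere
\]
\end{proof}

\subsection{Tail estimates}
After a blow-up the total mass is no longer bounded. We therefore need estimates that tolerate some growth at infinity, in the spirit of \cite{DH}. Fix $\gamma>N$ such that
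\[
(\gamma-N)|p-2|\le\frac{sp}2,\qquad\gamma-N\le\frac{\kappa sp}4 .
\]

\begin{proposition}\label{tail}
There is $t_*>0$, depending only on the data, with the following property. Suppose that $\tau>0$ and $\int_{B_\rho}|u(\tau)|\le\rho^\gamma$ for all $\rho\ge1$. If $I=(\tau,t)\subset(0,T)$ and $|I|\le t_*$, then
\[
\Phi_2(u;I)\le C|I|^\kappa,\qquad\int_I\int_{B_2}|u|^q\le C .
\]
\end{proposition}
\begin{proof}
Let $\Phi^*(t)=\sup_{\rho\ge1}\rho^{-\gamma}\Phi_\rho(u;(\tau,t))$. By \eqref{crude}, $\Phi^*$ is finite and continuous, and $\Phi^*(\tau)=0$.

Suppose that $\Phi^*(t)\le1$. By \eqref{mass} there is $C_0\ge1$ such that $\int_{B_\rho}|u|\le C_0\rho^\gamma$ on $[\tau,t]$ for all $\rho\ge1$. Given $\rho\ge1$, rescale by \eqref{scale} with $r=\rho$ and $h=4^\gamma C_0\rho^{\gamma-N}$. The rescaled interval has length
\[
|I|\rho^{-sp}h^{p-2}\le C|I|\rho^{-sp/2},
\]
which is at most $1$ if $t_*$ is small. So Lemma \ref{unit} applies. For $\rho=1$ it gives the $L^q$ bound, and for every $\rho\ge1$ it gives
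\[
G_\rho(u;I)\le C\rho^\gamma\big(|I|\rho^{-sp/2}\big)^\kappa\le C|I|^\kappa\rho^{N-\kappa sp/4}.
\]
In the definition of $\Phi_\rho$, split the $y$-integral into $B_{2\rho}$ and the annuli $B_{2^{k+1}\rho}\setminus B_{2^k\rho}$, $k\ge1$. On the annuli use $|\delta u|^{p-1}\le C|u(x)|^{p-1}+C|u(y)|^{p-1}$. We find
\[
\Phi_\rho(u;I)\le C\sum_{k\ge0}2^{-kN}G_{2^k\rho}(u;I)\le C|I|^\kappa\rho^N .
\]
Thus $\Phi^*(t)\le1$ implies $\Phi^*(t)\le C|I|^\kappa\le1/2$, if $t_*$ is small. By continuity, $\Phi^*(t)\le1$ whenever $|I|\le t_*$, and the claims follow.
\end{proof}

\begin{corollary}\label{glob}
Let $\sup_t\|u(t)\|_{L^1}\le M$, with $M>0$. If $tM^{p-2}R^{-\lambda}\le t_*$, then
\[
\Phi_{2R}(u;(0,t))\le CM\big(tM^{p-2}R^{-\lambda}\big)^\kappa .
\]
In particular, $\Phi_R(u;(0,T))\to0$ as $R\to\infty$. Moreover, $u$ has an initial trace $\mu$ with $|\mu|(\RR^N)\le M$, and
\begin{equation}\label{tracerate}
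\Big|\int u(t)\varphi\,dx-\int\varphi\,d\mu\Big|\le C(\varphi,M,T)\,t^\kappa\qquad\text{for }\varphi\in C_c^\infty(\RR^N).
\end{equation}
\end{corollary}
\begin{proof}
Rescale with $r=R$ and $h=MR^{-N}$, apply Proposition \ref{tail}, and let $\tau\downarrow0$. The remaining claims follow from $\lambda>0$ and the weak formulation.
\end{proof}

\subsection{Kato's identity and the good term}

\begin{lemma}\label{kato}
Let $u,v$ be solutions and $w=u-v$. As $t\downarrow0$, the functions $w_\pm(t)$ converge vaguely to finite measures $\nu_\pm$. There are finite measures $\D_t\ge0$ on $\RR^N$, nondecreasing in $t$, with the following properties.
\begin{enumerate}
\item[\rm(a)] $\D_t(\RR^N)\to0$ as $t\downarrow0$.
\item[\rm(b)] If $\eta$ is a cutoff for $B_\rho$, then for both signs
\[
\Big|\int w_\pm(t)\eta\,dx-\int\eta\,d\nu_\pm+\int\eta\,d\D_t\Big|\le C\Phi_{2\rho}(u;(0,t))+C\Phi_{2\rho}(v;(0,t)).
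\]
\item[\rm(c)] For every open set $O$,
\[
\D_t(O)\ge\frac12\int_0^t\iint_{\{x\in O,\ w(x)>0\ge w(y)\}}KY\,dx\,dy\,dt .
\]
\end{enumerate}
Under \eqref{scale}, the measures $\nu_\pm$ and $\D_t$ transform like masses.
\end{lemma}
\begin{proof}
In \eqref{chain} take $\Theta=\Theta_n$, with $\Theta_n=0$ on $(-\infty,0]$ and $\Theta_n=1$ on $[1/n,\infty)$. The first and third terms converge by dominated convergence. Hence the second term converges to a positive functional of $\eta$, that is, to a measure $\D_{\tau,t}\ge0$:
\begin{equation}\label{kato2}
\int w_+\eta\,\Big|_\tau^t+\int\eta\,d\D_{\tau,t}=-\frac12\int_\tau^t\!\!\iint KY\,\overline{\mathbf 1_{\{w>0\}}}\,\delta\eta .
\end{equation}
These measures are additive in the time interval. By Fatou's lemma, $\D_{\tau,t}$ satisfies (c) with the time integral taken over $(\tau,t)$.

Let $\eta$ be a cutoff for $B_R$ and let $R\to\infty$. By Corollary \ref{glob},
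\[
\|w_+(t)\|_{L^1}+\D_{\tau,t}(\RR^N)=\|w_+(\tau)\|_{L^1}.
\]
So $\|w_+(t)\|_{L^1}$ is monotone and bounded, and the increasing limit $\D_t=\lim_{\tau\downarrow0}\D_{\tau,t}$ is finite and satisfies (a) and (c).

Letting $\tau\downarrow0$ in \eqref{kato2} shows that $\nu_+$ exists and gives (b) for $w_+$. The statements for $w_-=w_+-w$ follow by subtracting the equation for $w$. The scaling of $\D_t$ is read off from \eqref{kato2}.
\end{proof}

\section{Uniqueness for nonlocal parabolic $p$-Laplace equations}\label{sec4}

The main step is to show that no mass is shared between $w_+$ and $w_-$ at time zero.

\begin{proposition}\label{sing}
The measures $\nu_+$ and $\nu_-$ of Lemma \ref{kato} are mutually singular.
\end{proposition}
\begin{proof}
Suppose that they are not. By Lemma \ref{kato}, applied to the pairs $(u,0)$ and $(v,0)$, the function $|u(t)|+|v(t)|$ converges vaguely to a finite measure $m$ as $t\downarrow0$. Clearly $\nu_\pm\le m$.

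\step1{Choosing a point}
The densities of $\nu_+$ and $\nu_-$ with respect to $m$ are both positive on a set of positive $m$-measure. By Lemma \ref{kato}(a), the density of $\D_{1/n}$ with respect to $m$ decreases to zero $m$-a.e. Lebesgue measure has finite density with respect to $m$ at $m$-a.e.\ point. So there is a point, which we take to be the origin, where
\begin{equation}\label{point}
\lim_{r\to0}\frac{\nu_\pm(B_r)}{m(B_r)}>0,\qquad
\lim_{n\to\infty}\lim_{r\to0}\frac{\D_{1/n}(B_r)}{m(B_r)}=0,\qquad
\liminf_{r\to0}\frac{m(B_r)}{r^N}>0 .
\end{equation}

\step2{Choosing the scales}
Since $\gamma>N$, the quantity $r^{-\gamma}m(B_r)$ tends to infinity as $r\to0$. It tends to zero as $r\to\infty$. Hence there are arbitrarily small dyadic radii $r$ at which it is at least as large as at every larger dyadic radius. For these radii,
\begin{equation}\label{record}
m(B_{2^kr})\le2^{k\gamma}m(B_r)\qquad\text{for all }k\ge0 .
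\end{equation}
From now on $r\to0$ along such radii. Put
\[
h=2\cdot4^\gamma r^{-N}m(B_r),\qquad t_r=r^{sp}h^{2-p}.
\]
Then $t_r\to0$. If $p\ge2$, this follows from the lower bound for $h$ in \eqref{point}. If $p<2$, it follows from $h\le C\,m(\RR^N)r^{-N}$ and $\lambda>0$.

\step3{Rescaling}
Rescale $u$ and $v$ by \eqref{scale}, and mark rescaled objects with a tilde. Fix $r$. By \eqref{record} and vague convergence, for all sufficiently small $\tau$ we have
\[
\int_{B_\rho}\big(|\tilde u(\tau)|+|\tilde v(\tau)|\big)\le\rho^\gamma\qquad\text{for all }\rho\ge1 .
\]
Here only finitely many dyadic $\rho$ need to be checked, because the total mass is bounded in time. We apply Proposition \ref{tail} and let $\tau\downarrow0$. For $t\le t_*$ this gives, uniformly in $r$,
\begin{equation}\label{unif}
\Phi_2(\tilde u;(0,t))+\Phi_2(\tilde v;(0,t))\le Ct^\kappa,\qquad\int_0^{t_*}\!\!\int_{B_2}(|\tilde u|+|\tilde v|)^q\le C .
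\end{equation}
By \eqref{point}, \eqref{record} and $t_r\to0$, there is $c_0>0$ such that for small $r$
\begin{equation}\label{small}
\tilde\nu_\pm(B_1)\ge c_0,\qquad\text{while}\qquad\tilde\D_{t_*}(B_2)=\frac{\D_{t_*t_r}(B_{2r})}{hr^N}\to0 .
\end{equation}
Lemma \ref{kato}(b) now provides $t_1\in(0,t_*]$, independent of $r$, such that for small $r$
\begin{equation}\label{both}
\int_{B_2}\tilde w_\pm(t)\ge\frac{c_0}2\qquad\text{for all }t\le t_1 .
\end{equation}

\step4{Using the good term}
By \eqref{unif}, we have $\int_{B_2}(|\tilde u|+|\tilde v|)^q\le2C/t_1$ for all $t$ in a subset of $(0,t_1)$ of measure at least $t_1/2$. For such $t$, and for $L>1$, let
\[
S_\pm=\{x\in B_2:\ \pm\tilde w\ge1/L,\ \ |\tilde u|+|\tilde v|\le L\}.
\]
The integral of $\tilde w_\pm$ over $B_2\setminus S_\pm$ is at most $|B_2|/L+2CL^{1-q}/t_1$. Since $q>1$, we can fix $L$, independent of $r$, so that this is at most $c_0/4$. Then \eqref{both} gives $|S_\pm|\ge c_0/(4L)$.

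For $x\in S_+$ and $y\in S_-$ we have $\delta\tilde u-\delta\tilde v\ge2/L$ and $|\delta\tilde u|,|\delta\tilde v|\le2L$. Hence $\tilde K\tilde Y\ge c(L)>0$ on $S_+\times S_-$. By Lemma \ref{kato}(c),
\[
\tilde\D_{t_*}(B_2)\ge\frac{t_1}4\,c(L)\Big(\frac{c_0}{4L}\Big)^2 .
\]
The right-hand side does not depend on $r$. This contradicts \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Initial traces exist by Corollary \ref{glob}. Since $\nu_+-\nu_-=\mu_1-\mu_2$, Proposition \ref{sing} gives $\nu_+=(\mu_1-\mu_2)^+$. Letting $\rho\to\infty$ in Lemma \ref{kato}(b), we obtain \eqref{contr}. Uniqueness follows.

It remains to prove existence. Let $\mu_n\in L^1\cap L^2$ be mollifications of $\mu$, so that $\|\mu_n\|_{L^1}\le M:=|\mu|(\RR^N)$. The theory of monotone operators on $\{f\in L^2:[f]<\infty\}$ \cite[Chapter 2]{Lions} gives solutions $u_n\in C([0,T];L^2)$ with $u_n(0)=\mu_n$ and
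\[
\frac d{dt}\|u_n\|_{L^2}^2\le-c\,[u_n]^p .
\]
Testing with $T_1(ju_n)$ and letting $j\to\infty$ shows that $\|u_n(t)\|_{L^1}\le M$. The fractional Gagliardo--Nirenberg inequality
\[
\|f\|_{L^2}^{2+2\lambda/N}\le C[f]^p\,\|f\|_{L^1}^{2+2\lambda/N-p}
\]
then yields
\[
\|u_n(\tau)\|_{L^2}^2+\int_\tau^T[u_n]^p\,dt\le C(M)\,\tau^{-N/\lambda}.
\]
For $t\ge\tau$, the equation bounds $\partial_tu_n$ in $L^{p'}(W^{-s,p'}(B_R))$ for every $R$. By the Aubin--Lions lemma, a subsequence converges a.e.\ to a function $u$. Then $J(\delta u_n)\rightharpoonup J(\delta u)$ in $L^{p'}(d\mathfrak n\,dt)$ for $t\ge\tau$, so $u$ solves \eqref{par}. Its continuity in $L^2_{\rm loc}$ follows from the equation in the standard way. Finally, \eqref{tracerate} holds uniformly in $n$, so the initial trace of $u$ is $\mu$.
\end{proof}

\section{Selection of scales for elliptic equations}\label{sec5}

From now on, $u$ and $v$ are renormalized solutions of \eqref{ell} with the same datum $\mu$. We put $\sigma=2|\mu|$, extended by zero outside $\Om$.

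\subsection{A common majorant}

\begin{lemma}\label{major}
There is a nonnegative renormalized solution $z^0$ with datum $\sigma$ such that $|u|\le z^0$ and $|v|\le z^0$ a.e.
\end{lemma}
\begin{proof}
Let $\rho_k$ be the sum of the four measures $\lambda_k^\pm$ associated with $u$ and $v$. Then $\rho_k\to2|\mu_s|$ narrowly. The measure $\sigma_k=2|\mu_0|+\rho_k$ is diffuse and dominates $|\mu_k^u|$ and $|\mu_k^v|$. Let $z_k\ge0$ be a renormalized solution with datum $\sigma_k$.

For $L>k$, the function $\varphi=(T_ku-T_Lz_k)_+$ vanishes quasi-everywhere on $\{z_k\ge L\}$. So \eqref{ren} gives
\[
\int\big(A(\nabla T_ku)-A(\nabla T_Lz_k)\big)\cdot\nabla\varphi\,dx=\int\varphi\,d(\mu_k^u-\sigma_k)\le0 .
\]
Hence $T_ku\le z_k$. Since $A$ is odd, the same argument applies to $-u$ and to $\pm v$. By Theorem \ref{dmop}, a subsequence of $z_k$ converges a.e.\ to the required $z^0$.
\end{proof}

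We take the superharmonic representative of $z^0$ and set
\[
z=1+z^0,\qquad\ell_u=u/z,\qquad\ell_v=v/z .
\]

\subsection{Energy estimate for quotients}
The energy $\int|\nabla z|^p/z$ diverges when $\mu_s\ne0$. The next lemma shows that the corresponding energy of a quotient is finite. It takes the place of the good term.

\begin{lemma}\label{picone}
We have $|\ell_u|\le1$ and $\ell_u\in W^{1,p}(\Om)$, and
\[
e_u:=\frac1z\big(A(\nabla u)-A(\ell_u\nabla z)\big)\cdot(\nabla u-\ell_u\nabla z)\in L^1(\Om).
\]
The same holds for $v$.
\end{lemma}
\begin{proof}
Let $u_k=T_ku$, $Z_k=1+T_kz^0$ and $\ell_k=u_k/Z_k\in W_0^{1,p}(\Om)$. Then $|\ell_k|\le1$ and
\[
\nabla\ell_k=\frac{\nabla u_k-\ell_k\nabla Z_k}{Z_k},\qquad|\nabla\ell_k|\le\frac{|\nabla u|}{1+|u|}+\frac{|\nabla z|}z .
\]
By \eqref{log}, the limit $\ell_u$ belongs to $W^{1,p}(\Om)$.

Test \eqref{ren} for $u$ with $\ell_k$, and for $z^0$ with $|\ell_k|^p/p$. The measure in the equation for $T_kz^0$ is nonnegative. Using the homogeneity of $A$, we get
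\begin{align*}
\int A(\nabla u_k)\cdot\nabla\ell_k&\le|\mu_k^u|(\Om),\\
\int A(\ell_k\nabla Z_k)\cdot\nabla\ell_k&=\int A(\nabla Z_k)\cdot\nabla\frac{|\ell_k|^p}p\ge0 .
\end{align*}
Subtract the second relation from the first. The resulting integrand is nonnegative, and it equals $e_u$ on $\{z^0<k\}$. Since $|\mu_k^u|(\Om)$ stays bounded as $k\to\infty$, the claim follows.
\end{proof}

We put $e=e_u+e_v$, extended by zero outside $\Om$.

\subsection{Good scales}
Fix $b$ with $p-1<b<N(p-1)/(N-1)$, and define $\theta$ by
\begin{equation}\label{theta}
\frac1\theta+\frac1b=p' .
\end{equation}
Then $\theta<1$. We take $b$ so close to $p-1$ that $\theta\ge1/p$.

For $x\in\Om\cap\operatorname{spt}\sigma$ and $j\in\mathbb Z$, let
\[
r_j=2^{-j},\qquad B^j=B_{r_j}(x),\qquad a_j=\Big(\frac{\sigma(B^j)}{r_j^{N-p}}\Big)^{\frac1{p-1}} .
\]
Call $j$ \emph{admissible} if $4B^j\subset\Om$. For such $j$, put
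\[
m_j=\inf_{2B^j}z,\qquad\beta_j=m_j-\inf_{4B^j}z .
\]
We display the dependence on $x$ when it is needed. Theorem \ref{super}(a), applied to $z$ and to $z-\inf_{4B^j}z$, gives
\begin{equation}\label{wh}
\Big(\fint_{2B^j}z^b\Big)^{1/b}\le Cm_j,\qquad
\Big(\fint_{2B^j}|\nabla z|^b\Big)^{1/b}\le\frac{C\beta_j}{r_j},\qquad
\fint_{2B^j}\frac{|\nabla z|}z\le\frac C{r_j}.
\end{equation}
Testing the equation for $z$ with a cutoff for $B^j$, we deduce
\begin{equation}\label{am}
a_j\le C\beta_j\le Cm_j .
\end{equation}

As in \eqref{record}, we use the scales at which a record is set:
\[
\mathcal R(x)=\{j\in\mathbb Z:\ a_i\le2^{(j-i)/2}a_j\ \text{ for all }i\le j\}.
\]
For $j\in\mathcal R(x)$ we have $\sigma(2B^j)\le C\sigma(B^j)$.

\begin{lemma}\label{many}
There is $M$, depending only on the data, with the following property. Let $\mathcal G(x)$ be the set of admissible $j\in\mathcal R(x)$ with $\beta_j\le Ma_j$. Then
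\[
\sum_{j\in\mathcal G(x)}\frac{a_j}{m_j}=\infty\qquad\text{for }|\mu_s|\text{-a.e. }x .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{wolff} we may assume that $S_n:=\sum_{j=0}^na_j\to\infty$. Below, $n$ is large and $C_x$ denotes finite constants independent of $n$.

Let $P$ be the Poisson modification of $z$ in $B^n$. Its Riesz measure vanishes in $B^n$. For admissible $j<n$ it gives the mass $\sigma(B^j)$ to $B^j$. To see this, test with functions in $C_c^\infty(B^j)$ that equal $1$ near $\overline{B^n}$, and let them increase to $\mathbf 1_{B^j}$. So Theorem \ref{super}(b) and (c) give
\begin{equation}\label{km}
m_n\le P(x)\le C_x+C_1S_n,
\end{equation}
where $C_1$ depends only on the data.

Since $p\le N$, we have $2^{j/2}a_j\to0$ as $j\to-\infty$. Hence, for each $i$, the maximum of $2^{j/2}a_j$ over $j\le i$ is attained. It is attained at some $j\in\mathcal R(x)$, and then $a_i\le2^{-(i-j)/2}a_j$. Summing over $i$, we get
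\[
S_n\le C_x+4\sum_{j\in\mathcal R(x),\ 0\le j\le n}a_j .
\]
The sum of the $\beta_j$ telescopes. By \eqref{km}, the admissible indices $j\le n$ with $\beta_j>Ma_j$ therefore contribute at most $m_n/M\le C_x+C_1S_n/M$ to the last sum. With $M=8C_1$ we obtain
\[
S_n\le C_x+8\Sigma_n,\qquad\Sigma_n:=\sum_{j\in\mathcal G(x),\ 0\le j\le n}a_j .
\]
Thus $\Sigma_n\to\infty$, and $m_n\le C\Sigma_n$ for large $n$. The Abel--Dini theorem gives $\sum_{j\in\mathcal G(x),\,j\ge0}a_j/\Sigma_j=\infty$, and the claim follows.
\end{proof}

Next we show that the energy of the quotients can be large only at few of these scales.

\begin{lemma}\label{few}
For $\ve>0$, let $\mathcal B_\ve(x)$ be the set of admissible $j\in\mathcal R(x)$ such that
\begin{equation}\label{bad}
\Big(\fint_{2B^j}e^\theta\Big)^{1/\theta}>\frac\ve{m_j}\Big(\frac{a_j}{r_j}\Big)^p .
\end{equation}
Then
\[
\int_\Om\ \sum_{j\in\mathcal B_\ve(x)}\frac{a_j(x)}{m_j(x)}\,d\sigma(x)\le\frac C\ve\int_\Om e\,dy .
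\]
\end{lemma}
\begin{proof}
Let $g=(\mathbf M(e^\theta))^{1/\theta}$, where $\mathbf M$ is the uncentered maximal operator. Since $\theta<1$, we have $\|g\|_{L^1}\le C\|e\|_{L^1}$.

Put $t_j(x)=(a_j(x)/r_j)^p$, so that $t_jr_j^N=a_j\sigma(B^j)$. By \eqref{wh} there is $C_2$ such that
\[
E_j(x)=\{y\in B^j:\ z(y)\le C_2m_j(x)\}
\]
has measure at least $|B^j|/2$. Consequently
\begin{equation}\label{spread}
\frac{a_j(x)}{m_j(x)}\le\frac C{\sigma(B_{r_j}(x))}\int_{E_j(x)}\frac{t_j(x)}{z(y)}\,dy .
\end{equation}

Fix $y\in\Om$ with $g(y)z(y)<\infty$, and let
\[
\tau_j=\sup\{t_j(x):\ j\in\mathcal B_\ve(x),\ y\in E_j(x)\},\qquad\sup\emptyset:=0 .
\]
If $y\in E_j(x)$, then $m_j(x)\le z(y)$. So \eqref{bad} gives $\tau_j\le g(y)z(y)/\ve$.

The nonzero $\tau_j$ grow geometrically. Indeed, let $i\le j$, $j\in\mathcal R(x)$ and $y\in B_{r_i}(x')\cap B_{r_j}(x)$. Then $B_{r_i}(x')\subset B_{4r_i}(x)$, and hence
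\[
a_i(x')\le Ca_{i-2}(x)\le C2^{(j-i)/2}a_j(x).
\]
This shows that $\tau_i\le C2^{-p(j-i)/2}\tau_j$ whenever $i\le j$ and $\tau_j>0$. Therefore
\begin{equation}\label{geom}
\sum_j\tau_j\le C\sup_j\tau_j\le\frac C\ve\,g(y)z(y).
\end{equation}
Covering $B_r(y)$ by boundedly many balls of radius $r/2$, we also see that
\begin{equation}\label{cover}
\int_{B_r(y)}\frac{d\sigma(x)}{\sigma(B_r(x))}\le C(N)\qquad\text{for every }r>0 .
\end{equation}

Now sum \eqref{spread} over $j\in\mathcal B_\ve(x)$, integrate with respect to $\sigma$, and exchange the integrals. By \eqref{cover} and \eqref{geom}, the result is at most $C\ve^{-1}\int g\,dy$.
\end{proof}

\section{Uniqueness for elliptic $p$-Laplace equations}

Put $X=A(\nabla u)-A(\nabla v)\in L^1(\Om)$. We first show that the two fluxes agree to leading order near typical singular points.

\begin{proposition}\label{flux}
For $|\mu_s|$-a.e.\ $x$ there is a sequence of radii $r\to0$ along which
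\[
\sigma(B_{2r}(x))\le C\sigma(B_r(x))\qquad\text{and}\qquad\frac1{r\,\sigma(B_r(x))}\int_{B_{2r}(x)}|X|\,dy\to0 .
\]
\end{proposition}
\begin{proof}
By Lemmas \ref{many} and \ref{few}, for $|\mu_s|$-a.e.\ $x$ the set $\mathcal G(x)\setminus\mathcal B_{1/n}(x)$ is infinite for every $n$. Fix such a point. There is then a sequence $j\to\infty$ in $\mathcal G(x)$ along which, writing $B=2B^j$, $r=r_j$, $a=a_j$ and $m=m_j$,
\begin{equation}\label{good}
\Big(\fint_Be^\theta\Big)^{1/\theta}=o(1)\,\frac1m\Big(\frac ar\Big)^p,\qquad\Big(\fint_B|\nabla z|^b\Big)^{1/b}\le C\frac ar .
\end{equation}
The doubling property holds because $j\in\mathcal R(x)$. Let $F=(a/r)^{p-1}$, so that $Fr^N=r\sigma(B^j)$. We must show that $\fint_B|X|=o(F)$.

\step1{The quotient is almost constant}
Apply Lemma \ref{alg} with $\xi=\nabla u$ and $\zeta=\ell_u\nabla z$, for which $\mathcal M=ze_u$. Since $z\ge m$ in $B$,
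\[
|\nabla\ell_u|\le\alpha\frac{|\nabla z|}z+C_\alpha e^{1/p}m^{-1/p'}\qquad\text{in }B .
\]
Let $c_u=\fint_B\ell_u$. We use Poincar\'e's inequality, \eqref{wh}, \eqref{good} and $\theta\ge1/p$ to get
\[
\fint_B|\ell_u-c_u|\le C\alpha+C_\alpha\,o(1)\,\frac am .
\]
By \eqref{am} we have $a\le Cm$, and $\alpha$ is arbitrary. Hence $\fint_B|\ell_u-c_u|\to0$.

\step2{The fluxes are almost proportional}
By H\"older's inequality, \eqref{theta}, \eqref{wh} and \eqref{good},
\[
\fint_B(ze)^{1/p'}\le\Big[\Big(\fint_Bz^b\Big)^{1/b}\Big(\fint_Be^\theta\Big)^{1/\theta}\Big]^{1/p'}=o(F).
\]
The second inequality of Lemma \ref{alg} therefore gives
\[
\fint_B|A(\nabla u)-J(\ell_u)A(\nabla z)|\le C\alpha F+C_\alpha\,o(F)
\]
for every $\alpha$, so the left-hand side is $o(F)$.

Since $|\ell_u|\le1$, Step 1 shows that $\fint_B|J(\ell_u)-J(c_u)|^d\to0$ for every finite $d\ge1$. As $b>p-1$, H\"older's inequality and \eqref{good} allow us to replace $J(\ell_u)$ by $J(c_u)$. The same reasoning applies to $v$. Thus
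\begin{equation}\label{prop}
\fint_B|A(\nabla u)-J(c_u)A(\nabla z)|+\fint_B|A(\nabla v)-J(c_v)A(\nabla z)|=o(F).
\end{equation}

\step3{Identifying the constants}
Let $\eta$ be a cutoff for $B^j$. Since $u$ and $v$ have the same datum, $\int X\cdot\nabla\eta=0$. On the other hand,
\[
\int A(\nabla z)\cdot\nabla\eta=\int\eta\,d\sigma\ge\sigma(B^j)=Fr^{N-1}.
\]
Together with \eqref{prop}, these relations give $J(c_u)-J(c_v)\to0$. Since $\fint_B|A(\nabla z)|\le CF$, a second use of \eqref{prop} yields $\fint_B|X|=o(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Existence is part of Theorem \ref{dmop}. To prove uniqueness, let $w=u-v$ and $\Theta=\arctan$. We extend all functions and measures by zero outside $\Om$.

\step1{The defect measure}
Put $w_k=T_ku-T_kv$ and $X_k=A(\nabla T_ku)-A(\nabla T_kv)$. For $\varphi\in C^1(\RR^N)$, the function $\Theta(w_k)\varphi$ is admissible in \eqref{ren}. Hence
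\begin{equation}\label{defect}
\int\Theta(w_k)X_k\cdot\nabla\varphi\,dx=\int\varphi\,d\nu_k-\int\varphi\,dD_k,
\end{equation}
where
\[
\nu_k=\Theta(w_k)(\mu_k^u-\mu_k^v),\qquad D_k=\Theta'(w_k)\,X_k\cdot\nabla w_k\,dx\ge0 .
\]
The measures $\nu_k$ have bounded total variation. Taking $\varphi=1$ shows that the same is true of $D_k$. Along a subsequence, $\nu_k\to\nu$ and $D_k\to D$ against continuous functions on $\overline\Om$.

Since $u$ and $v$ are finite quasi-everywhere, $(\mathbf 1_{\{|u|<k\}}-\mathbf 1_{\{|v|<k\}})\mu_0\to0$ in total variation. The remaining terms of $\nu_k$ are bounded by $2\rho_k$, with $\rho_k$ as in the proof of Lemma \ref{major}. Using also Fatou's lemma, we obtain
\begin{equation}\label{limits}
|\nu|\le4|\mu_s|,\qquad D\ge\Theta'(w)\,X\cdot(\nabla u-\nabla v)\,dx\ge0 .
\end{equation}
Let $\varpi=\nu-D$. By dominated convergence, \eqref{defect} becomes
\begin{equation}\label{div}
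\int\varphi\,d\varpi=\int\Theta(w)X\cdot\nabla\varphi\,dx\qquad\text{for all }\varphi\in C^1(\RR^N).
\end{equation}
In particular $\varpi(\RR^N)=0$. Moreover, $\varpi^+\le4|\mu_s|\le2\sigma$.

\step2{The defect vanishes}
Suppose that $\varpi^+\ne0$. At $\varpi^+$-a.e.\ point $x$, the conclusion of Proposition \ref{flux} holds and
\[
\lim_{r\to0}\frac{\varpi^+(B_r(x))}{\sigma(B_r(x))}>0,\qquad\lim_{r\to0}\frac{\varpi^-(B_r(x))}{\sigma(B_r(x))}=0 .
\]
Fix such a point and let $r\to0$ along the radii of Proposition \ref{flux}. In \eqref{div}, let $\varphi$ be a cutoff for $B_r(x)$. By the doubling property,
\[
\varpi^+(B_r(x))\le\varpi^-(B_{2r}(x))+\frac Cr\int_{B_{2r}(x)}|X|\,dy=o\big(\sigma(B_r(x))\big).
\]
This is a contradiction. So $\varpi^+=0$, and since $\varpi(\RR^N)=0$, we conclude that $\varpi=0$.

\step3{Conclusion}
We have shown that $D=\nu$, so $D$ is singular with respect to Lebesgue measure. By \eqref{limits} and \eqref{A}, $\nabla u=\nabla v$ a.e.

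By \eqref{log}, the functions $\sgn(u)\log(1+|u|)$ and $\sgn(v)\log(1+|v|)$ belong to $W_0^{1,p}(\Om)$. Hence $u$ and $v$, extended by zero, are locally absolutely continuous on almost every line parallel to the first axis. On almost every such line they have the same derivative, and both vanish outside $\Om$. Therefore $u=v$ a.e.
\end{proof}

\begin{remark}
By Theorem \ref{thmB}, the convergence in the stability theorem \cite[Theorem 3.4]{DMOP} holds for the whole sequence when the operator satisfies \eqref{A}. The limit does not depend on the chosen approximation of $\mu$.
\end{remark}

\begin{remark}\label{rem:open}
The homogeneity of $A$ is used in Lemma \ref{picone}, so Theorem \ref{thmB} does not cover all the operators of \cite{DMOP}. Theorem \ref{thmA} is restricted to solutions of finite mass and to the range \eqref{range}, which is the range of the source-type solutions in \cite{V1,V2}. Neither proof settles uniqueness for the local $p$-Laplace evolution with a general measure as initial datum. That equation has no good term, and it is not homogeneous in $u$.
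\end{remark}

\end{document}
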